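\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\e}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\F}{{\cal F}}
\newcommand{\M}{{\cal M}}
\newcommand{\E}{{\cal E}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Poi}{\mathrm{Poisson}}
\newcommand{\asat}{\alpha_{\mathrm{sat}}}
\newcommand{\acond}{\alpha_{\mathrm{cond}}}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}

\begin{document}

\title{The condensation threshold of the random $K$-sat model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Krzakala, Montanari, Ricci-Tersenghi, Semerjian and Zdeborov\'a \cite{KMRSZ} predicted that the replica-symmetric formula for the number of solutions of a random $K$-sat formula holds until the one-step cavity equation with Parisi parameter $m=1$ acquires a solution of negative complexity. We prove this for every $K\geq 3$, together with the corresponding statement at every positive temperature. The proof follows the interpolation of Franz--Leone and Panchenko--Talagrand up to the first time at which it stops being exact.
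\end{abstract}

\section{Introduction.}

Fix an integer $K\geq 2$, a density $\alpha>0$ and $b\in(0,1]$. For arguments in $[0,1]$ write $x^{(+)}=x$, $x^{(-)}=1-x$ and
$$
w(x_1,\ldots,x_K)=1-b\,x_1\cdots x_K .
$$
A random clause consists of $K$ uniform indices $i_j\leq N$ and $K$ uniform signs $J_j$, all independent. It gives $\sigma\in\{0,1\}^N$ the weight $w(\sigma_{i_1}^{(J_1)},\ldots,\sigma_{i_K}^{(J_K)})$. Take $\Poi(\alpha N)$ independent clauses, with weights $w_a(\sigma)$, and set
$$
Z_N=\sum_{\sigma}\prod_{i\leq N}h_i(\sigma_i)\prod_a w_a(\sigma).
$$
Here the $h_i$ are independent copies of a random function $h:\{0,1\}\to(0,\infty)$ such that $(h(0),h(1))$ is exchangeable and $\log h(0)$ is integrable. The $K$-sat model at inverse temperature $\beta$ is the case $h\equiv1$, $b=1-e^{-\beta}$; other $h$ will arise in the proofs. For $b<1$ put $F_N=N^{-1}\e\log Z_N$. When $b=1$ we always take $h\equiv 1$ and $K\geq3$, and $Z_N$ counts satisfying assignments. Our aim is to decide exactly when $Z_N$ grows at the rate given by the replica-symmetric formula. The first density at which this fails is called the condensation threshold.

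Two functionals enter the answer. Let $k$ be $\Poi(\alpha K)$ and let $J_a$ be uniform signs. Given inputs $x=(x_{a,j})$ in $[0,1]$, define
\begin{equation}
z_\sigma(x)=h(\sigma)\prod_{a\leq k}w(\sigma^{(J_a)},x_{a,1},\ldots,x_{a,K-1}),\qquad
z=z_0+z_1,\qquad x_0=\frac{z_1(x)}{z(x)}.
\label{star}
\end{equation}
We refer to (\ref{star}) as the star and to $x_0$ as its output. All laws of inputs are assumed invariant under $x\mapsto 1-x$. If the inputs are i.i.d. with law $\zeta$, we denote the law of the output by $T\zeta$ and put
\begin{equation}
\Xi(\zeta)=-\e\log w(x_1,\ldots,x_K),\qquad
\Phi(\zeta)=\e\log z(x)+\alpha(K-1)\Xi(\zeta).
\label{Phi}
\end{equation}
If $\Xi(\zeta)=\infty$ we set $\Phi(\zeta)=\infty$. The replica-symmetric value is $\Phi_0=\inf_\zeta\Phi(\zeta)$. Every $\Phi(\zeta)$ is an upper bound on the growth rate \cite{FL,PT}, so only a minimizer can give the correct one.

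A {\it refinement} of $\zeta$ is a law $\pi$ of a pair $(x,y)\in[0,1]^2$, invariant under $(x,y)\mapsto(1-x,1-y)$, such that $x$ has law $\zeta$ and $\e(y|x)=x$. One should think of $x$ as the prior mean of a spin and of $y$ as its posterior mean after an observation. The trivial refinement $\pi_0$ has $y=x$. With $\Lambda(u)=u\log u$ and i.i.d. pairs of inputs of law $\pi$, the {\it complexity} of $\pi$ is
\begin{equation}
\Sigma(\pi)=\alpha(K-1)\,\e\Lambda\Bigl(\frac{w(y)}{w(x)}\Bigr)-\e\Lambda\Bigl(\frac{z(y)}{z(x)}\Bigr).
\label{Sigma}
\end{equation}
Since $z$ is affine in each input, $z(y)/z(x)$ is a probability density. Under this density the pair of outputs $(x_0,y_0)$ has a law $T\pi$, which is a refinement of $T\zeta$. The equation $T\pi=\pi$ is the one-step cavity equation at $m=1$ of \cite{MM,KMRSZ,MRS}.

We show that the replica-symmetric value is correct if and only if no solution of this equation that refines a minimizer of $\Phi$ has negative complexity. Theorem \ref{positive} treats $b<1$, Theorem \ref{zero} treats the limit $b\uparrow1$, and Theorem \ref{count} locates the threshold for the number of solutions. As in \cite{PT}, much of the work is done by the polynomial
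$$
\Gamma(u,v)=u^K-Kuv^{K-1}+(K-1)v^K,
$$
which is nonnegative on $[0,1]^2$ and vanishes there only if $u=v$. We write $c=\alpha K(K-1)$, and $C$ stands for constants that may change from line to line.

\section{Minimizers and a stability bound.}

In Sections 2--4 we assume $b<1$. A {\it mixture} $M$ is a probability measure on the set of laws $\zeta$. We define $\Phi(M)$ and $TM$ by letting each clause first draw its own $\zeta$ from $M$ and then draw i.i.d. inputs from $\zeta$; in particular $\Xi(M)=\int\Xi\,dM$. Mixtures of refinements and their complexity are defined in the same way.

\begin{proposition}\label{mix}
(a) The functional $\Phi$ attains its minimum over mixtures, and every minimizing mixture is a point mass at a fixed point of $T$.

(b) If $T\zeta=\zeta$, the same is true of $\Sigma$ on mixtures of refinements of $\zeta$.
\end{proposition}

{\bf Proof.} In both cases a continuous function is minimized over a weakly compact set. Let $M$ be a minimizer and $\nu=TM$.

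(a) Denote by $\zeta_n$ the $n$th moment of a law $\zeta$. Adding to the star a clause with inputs from $\zeta$ changes $\e\log z$ by
$$
\e\log w(x_0^{(J)},x_1,\ldots,x_{K-1})=-\sum_{n\geq1}\frac{b^n}{n}\nu_n\zeta_n^{K-1}.
$$
Differentiating the Poisson intensities therefore gives
\begin{equation}
\frac{d}{d\eps}\Phi\bigl((1-\eps)M+\eps\delta_\nu\bigr)\Big|_{\eps=0}
=-\alpha\int\sum_{n\geq1}\frac{b^n}{n}\Gamma(\nu_n,\zeta_n)\,M(d\zeta).
\label{first}
\end{equation}
This derivative is nonnegative, so $M=\delta_\nu$.

(b) Write $\pi_{n,l}=\e y^nx^l$. Expand $1/w(x)$ in a geometric series and use $\Lambda(1-u)=-u+\sum_{n\geq2}u^n/(n(n-1))$. For independent pairs whose laws $\pi^1,\ldots,\pi^K$ are refinements of $\zeta$, this yields
\begin{equation}
\e\Lambda\Bigl(\frac{w(y)}{w(x)}\Bigr)=C(\zeta)+\sum_{n\geq2,\,l\geq0}\frac{b^{n+l}}{n(n-1)}\prod_{j\leq K}\pi^j_{n,l}.
\label{series}
\end{equation}
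Adding a clause with inputs from $\pi$ multiplies $u=z(y)/z(x)$ by a ratio $u'$ of two values of $w$, and $\Lambda(uu')=u'\Lambda(u)+u\Lambda(u')$. The mean of the first term does not depend on $\pi$, because $u'$ is affine in each new $y$. The mean of the second is (\ref{series}) for the laws $\nu,\pi,\ldots,\pi$. So the analogue of (\ref{first}) holds with the terms $\Gamma(\nu_{n,l},\pi_{n,l})$ and the coefficients of (\ref{series}). The moments with $n\leq1$ are determined by $\zeta$, and again $M=\delta_\nu$.
\qed

Next we introduce trees. Given $\zeta$, a {\it unary factor} is a function $\sigma\mapsto w(\sigma^{(J)},x_1,\ldots,x_{K-1})$ with a uniform sign and i.i.d. inputs from $\zeta$. For $t\in[0,1]$, the {\it $t$-tree} of depth $R$ is grown from a root variable. Each variable at depth less than $R$ receives a copy of $h$, $\Poi((1-t)\alpha K)$ unary factors, and $\Poi(t\alpha K)$ clauses with uniform signs, each joining it to $K-1$ new variables. The variables at depth $R$ are called leaves. Their number has all exponential moments, uniformly in $t$. Give the spin at leaf $i$ the prior mean $x_i$, and denote by $W(x)$ the partition function and by $f(x)$ the Gibbs mean of the root.

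The {\it chain} of length $R$ is the Gibbs measure on $\sigma_0,\ldots,\sigma_R$ with weight
$$
\prod_{l=0}^R x_l^{\sigma_l}(1-x_l)^{1-\sigma_l}\prod_{l=1}^R w\bigl(\sigma_{l-1}^{(J_l)},\sigma_l^{(J'_l)},x_{l,1},\ldots,x_{l,K-2}\bigr),
$$
where the signs are uniform and all the $x$'s are i.i.d. with law $\zeta$. Let $\Cov_R$ be the Gibbs covariance of $\sigma_0$ and $\sigma_R$. Suppose that $T\zeta=\zeta$ and that the leaves of a $t$-tree have i.i.d. priors from $\zeta$. Summing out the spins off a path then produces a chain. More precisely, by the Palm formula for Poisson processes, the expected sum over the leaves of a function of the path to the root equals $(tc)^R$ times its expectation for the chain.

The following says that nonnegative complexity implies the Kesten--Stigum condition.

\begin{proposition}\label{KS}
If $T\zeta=\zeta$ and $\Sigma\geq0$ on all refinements of $\zeta$, then $\sup_R c^R\,\e\,\Cov_R^2<\infty$.
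\end{proposition}

{\bf Proof.} Let $a_R$ be $c^R$ times the expected mutual information between the two ends of the chain. By Pinsker's inequality it is enough to bound $a_R$. Fix $j\geq0$. In the $1$-tree of depth $j+1$ with priors from $\zeta$, reveal each spin at depth $j$ or $j+1$ independently with probability $\eps$. The prior and posterior means of the root define a refinement $\pi^\eps$ of $\zeta$.

Attach independent copies of this tree to the inputs of a clause, or of the star. Then $w(y)/w(x)$, respectively $z(y)/z(x)$, is the density of the revealed spins in the glued tree with respect to their law in the separate trees. So the two expectations in (\ref{Sigma}) are averages of relative entropies with respect to product measures. Each splits into the relative entropies of the marginals, one for each input, and a total correlation, that is, the sum of the marginal entropies minus the joint entropy. As $T\zeta=\zeta$, an input of the star has the same expected marginal term as an input of a clause. Both are counted $c$ times in (\ref{Sigma}), so these terms cancel.

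The total correlation is at most $\log 2$ times the number of revealed spins. It vanishes unless two different inputs have revealed spins. If exactly two spins are revealed, below different inputs, it is their mutual information. Pairs of inputs in a common clause enter (\ref{Sigma}) with the net weight
$$
\alpha(K-1)\binom K2-\alpha K\binom{K-1}2=\frac c2,
$$
and pairs in different clauses of the star enter with the weight $-c^2/2$. Hence
$$
0\leq\lim_{\eps\to0}\frac{2\Sigma(\pi^\eps)}{\eps^2}
=\sum_{l,l'\in\{j,j+1\}}(a_{l+l'+1}-a_{l+l'+2})
=a_{2j+1}+a_{2j+2}-a_{2j+3}-a_{2j+4}.
$$
It follows that $a_R\leq a_1+a_2$ for all $R\geq1$.
\qed

We will use this in terms of influences. For a leaf $i$ of the $t$-tree let $\Delta_i$ be the absolute difference between the values of $f$ at $x_i=1$ and $x_i=0$. In the chain the corresponding quantity is $|\Cov_R|/\Var(\sigma_R)$, and it does not depend on $x_R$. Moreover $\Var(\sigma_R)\geq(1-b)^2x_R(1-x_R)$, and $\zeta=T\zeta$ is carried by $(0,1)$. Under the hypotheses of Proposition \ref{KS} we thus have, for i.i.d. priors from $\zeta$,
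\begin{equation}
\e\sum_i\Delta_i^2\leq Ct^R,
\label{influence}
\end{equation}
with $C$ independent of $t$ and $R$.

\section{Interpolation with hierarchical trials.}

We recall the hierarchical bounds of \cite{PT}. Let $\M_0=[0,1]$ and let $\M_{l+1}$ be the space of probability measures on $\M_l$. A {\it trial} of depth $r\geq0$ consists of exponents $0<m_1<\ldots<m_r<1$ and an element $\mu\in\M_{r+1}$ invariant under the flip induced by $x\mapsto1-x$. It generates a path: $X_0$ has law $\mu$, then $X_l$ has law $X_{l-1}$, and the endpoint $y=X_r$ lies in $[0,1]$. A law $\zeta$ can be viewed as a trial of any depth in which $X_0$ determines $y$.

Let $W>0$ be a function of the endpoints of independent paths placed at the inputs of a clause, a star or a tree. Let $\F_l$ be generated by that structure and by the paths up to level $l$, and write $\e_l=\e(\cdot|\F_l)$. Define
\begin{equation}
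[W]_r=W,\qquad [W]_{l-1}=\bigl(\e_{l-1}[W]_l^{m_l}\bigr)^{1/m_l},\qquad
\rho=\prod_{l=1}^r\Bigl(\frac{[W]_l}{[W]_{l-1}}\Bigr)^{m_l}.
\label{recursion}
\end{equation}
The functional (\ref{Phi}) extends to trials, and to mixtures of trials with common exponents, by
$$
\Phi(\mu)=\e\log[z]_0-\alpha(K-1)\e\log[w]_0 .
$$
We use three known results. First, generate endpoints $y^\gamma$, $\gamma\in\mathbb{N}^r$, by letting each path branch into infinitely many conditionally independent continuations at each level. If $\la\cdot\ra$ is the average over $\gamma$ with the weights of an independent Derrida--Ruelle cascade with exponents $(m_l)$, then
\begin{equation}
\e\log[W]_0=\e\log\la W\ra
\label{cascade}
\end{equation}
by \cite[Proposition 2]{PT}. Second, for every $N$ and every trial,
\begin{equation}
F_N\leq\Phi(\mu).
\label{upper}
\end{equation}
This is \cite[Theorem 4]{PT}. It is stated there for even $K$, but for $K$-sat the proof only evaluates $\Gamma$ on $[0,1]^2$ and covers all $K$; see \cite[Section 6.5]{Tbook}. Third, the M\'ezard--Parisi formula states that
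\begin{equation}
F:=\lim_{N\to\infty}F_N=\inf\Phi(\mu),
\label{MP}
\end{equation}
where the infimum is over trials of all finite depths. Its lower bound was proved recently in \cite{OAI} and \cite{Pan}. We use the version of \cite{OAI}, whose lower bound allows any arity and an i.i.d. external field. (Unbounded $\log h$ is reached by truncation, since both sides are Lipschitz in $\log h\in L^1$.)

The map $T$ also extends to trials. Under the density $\rho$ associated with $z$, let $X'_r$ be the output of the star and $X'_{l-1}$ the conditional law of $X'_l$ given $\F_{l-1}$. Then $TM$ is the law of $X'_0$. Downward induction in (\ref{recursion}) gives the chain rule
\begin{equation}
[WW']_l=[W]_l\,[W']^{\rho}_l,
\label{chain}
\end{equation}
where the last bracket is computed under the density $\rho$ of $W$. In particular, if a clause is added to the star, then $\e\log[z]_0$ changes by $\e\log[w]_0$, where the first argument of $w$ is generated by the trial $TM$.

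Given $\zeta$, the {\it $t$-model} has $\Poi(t\alpha N)$ clauses and $\Poi((1-t)\alpha K)$ unary factors at each variable. This is the interpolating system of \cite[Section 2]{PT}. It is itself a model of the type considered here, with a different $h$. Denote its limiting free energy by $F(t)$. Its functional and its cavity map are
\begin{equation}
P_t(M)=\Phi\bigl(tM+(1-t)\delta_\zeta\bigr)-(1-t)\alpha(K-1)\Xi(\zeta),\qquad
T_tM=T\bigl(tM+(1-t)\delta_\zeta\bigr).
\label{Pt}
\end{equation}
The loss in the interpolation, $e(t)=P_t(\zeta)-F(t)$, is nonnegative and continuous, and $e(0)=0$.

For a trial $\mu$, put $V(\mu)=\e\,\Var(y|X_0)$ and $\mu_n=\mu_n(\gamma^1,\ldots,\gamma^n)=\e\, y^{\gamma^1}\cdots y^{\gamma^n}$. Inside $\la\cdot\ra$, the $\gamma^a$ are independent samples from the cascade.

\begin{proposition}\label{trial}
Let $\zeta$ minimize (\ref{Phi}), let $0<t<1$ and suppose that $e(t)>0$. Then there is a trial $\mu$ with $V(\mu)>0$ and $T_t\mu=\mu$ such that
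\begin{equation}
t\alpha(K-1)\,\e\Bigl\langle\Lambda\Bigl(\frac{w}{\la w\ra}\Bigr)\Bigr\rangle
=\e\Bigl\langle\Lambda\Bigl(\frac{z}{\la z\ra}\Bigr)\Bigr\rangle
\label{zerocomplexity}
\end{equation}
and
\begin{equation}
\sum_{n\geq1}b^{n-1}\e\la\Gamma(\mu_n,\zeta_n)\ra\leq\frac{C\sqrt{e(t)}}{t(1-t)}.
\label{near}
\end{equation}
In (\ref{zerocomplexity}), $w$ has inputs from $\mu$ and $z$ is the star of the mixture $t\delta_\mu+(1-t)\delta_\zeta$. The constant $C$ does not depend on $t$ or on the depth of $\mu$.
\end{proposition}

{\bf Proof.} By (\ref{MP}) for the $t$-model, some mixture of trials has $P_t(M)<P_t(\zeta)$. Let $r$ be the least depth at which this happens. Proposition \ref{mix}(a) shows that $r\geq1$. Minimize $P_t$ over mixtures of depth $r$ and over $0\leq m_1\leq\ldots\leq m_r\leq1$, reading a zero exponent as a geometric mean. The minimum is attained by compactness. If $m_1=0$ or $m_l=m_{l+1}$, two levels can be merged. If $m_r=1$, the endpoint can be replaced by its conditional mean, since $w$ and $z$ are affine in each input. Each case would lower the depth, so $0<m_1<\ldots<m_r<1$.

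Let $M$ be the minimizer and $\nu=T_tM$. By (\ref{chain}) and (\ref{cascade}), the computation (\ref{first}) holds for $P_t$ with $t\alpha$ in place of $\alpha$ and with the terms $\e\la\Gamma(\nu_n,\mu_n)\ra$. All cascade weights are positive, so for $M$-almost every $\mu$ the arrays $(y^\gamma)$ generated by $\mu$ and by $\nu$ have the same moments. The law of this array determines the trial, by the law of large numbers applied level by level. Thus $M=\delta_\mu$ with $T_t\mu=\mu$. We have $V(\mu)>0$, as otherwise the depth could be lowered to $0$.

If all the exponents are multiplied by $\lambda$, then $\e\log[W]_0$ becomes $\lambda^{-1}\e\log\la W^\lambda\ra$, with the original cascade. Differentiating at $\lambda=1$, once in (\ref{recursion}) and once in this expression, we find that the derivative equals
\begin{equation}
\e\rho\log W-\e\log[W]_0=\e\Bigl\langle\Lambda\Bigl(\frac{W}{\la W\ra}\Bigr)\Bigr\rangle.
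\label{scaling}
\end{equation}
The exponents of the minimizer are interior, and (\ref{zerocomplexity}) follows.

For (\ref{near}), let the clauses of the $t$-model have parameter $b_1$ and the unary factors have parameter $b_2$, keeping $\mu$ and $\zeta$ fixed. In a fixed neighbourhood of $(b,b)$ we have $\partial_i^2F_N\geq-C$ for $i=1,2$, because a second derivative of $\log Z_N$ is a variance plus the mean of the second derivative of the log-weight. The same formula and (\ref{cascade}) give $|\partial_i^2P_t|\leq C$, uniformly over trials. So each of the functions $P_t(\mu)-F_N$ and $P_t(\zeta)-F_N$ has second derivatives at most $C$. Each is nonnegative by (\ref{upper}), and is at most $e(t)+o(1)$ at $(b,b)$. By Taylor's formula their first derivatives at $(b,b)$ are at most $C\sqrt{e(t)}+o(1)$ in absolute value. Subtracting,
\begin{equation}
|\partial_iP_t(\mu)-\partial_iP_t(\zeta)|\leq C\sqrt{e(t)}.
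\label{grad}
\end{equation}
Since $T_t\mu=\mu$, the Palm formula and (\ref{chain}) give
$$
\partial_1P_t(\mu)=-t\alpha\sum_{n\geq1}b^{n-1}\e\la\mu_n^K\ra,\qquad
\partial_2P_t(\mu)=-(1-t)\alpha K\sum_{n\geq1}b^{n-1}\zeta_n^{K-1}\e\la\mu_n\ra.
$$
These formulas also hold for $\zeta$, since $T\zeta=\zeta$. Inserting them in (\ref{grad}) proves (\ref{near}).
\qed

\section{The criterion at positive temperature.}

\begin{theorem}\label{positive}
Let $K\geq2$, $\alpha>0$, $b<1$, and let $\zeta$ be any minimizer of (\ref{Phi}). The following are equivalent.
\begin{enumerate}
\item[(i)] $F=\Phi_0$.
\item[(ii)] No trial of depth one has $\Phi(\mu)<\Phi_0$.
\item[(iii)] $\Sigma(\pi)\geq0$ for every refinement $\pi$ of $\zeta$.
\item[(iv)] $\Sigma(\pi)\geq0$ for every refinement $\pi$ of $\zeta$ such that $T\pi=\pi$.
\end{enumerate}
\end{theorem}

Formula (\ref{MP}) by itself requires testing $\zeta$ against trials of every depth. Theorem \ref{positive} says that one step, with $m$ arbitrarily close to $1$, already detects every failure of the replica-symmetric formula.

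Property (i) was known at small density or high temperature \cite{T1,MS}. For large $K$, Coja-Oghlan, M\"uller and Ravelomanana \cite{CMR} proved that belief propagation gives the free energy provided that the spins decorrelate, and showed that this proviso fails at low temperature close to the satisfiability threshold. Exact condensation thresholds were found in \cite{CKPZ,CKM} for a large class of models, under symmetry assumptions that make $\zeta$ a point mass and exclude $K$-sat. For regular formulas with large $K$, see \cite{BC,SSZ}. The plan of following an interpolation from a trial that one more level cannot improve goes back to Talagrand's proof of the Parisi formula \cite{T2}. That proof rests on bounds for two coupled copies of the system; here their role is taken by Proposition \ref{trial}.

\medskip
{\bf Proof of Theorem \ref{positive}.} The bound (\ref{upper}) shows that (i) implies (ii). A refinement $\pi$ defines a trial of depth one, in which $X_0$ is the conditional law of $y$ given $x$. At $m_1=1$ its value is $\Phi(\zeta)$, and its left derivative in $m_1$ is $-\Sigma(\pi)$. So (ii) implies (iii). Proposition \ref{mix} gives the equivalence of (iii) and (iv).

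Now assume (iii), and suppose that $e(1)>0$. Let $t_0=\inf\{t:e(t)>0\}<1$. There is a sequence $t\downarrow t_0$ along which $0<e(t)\to0$. For each such $t$ let $\mu$ be the trial of Proposition \ref{trial}. All limits below are along this sequence or a subsequence. We will show that $V(\mu)=0$ eventually, which is a contradiction.

Consider the $t$-tree of depth $R$ with independent paths from $\mu$ at the leaves, and let $\rho$ be the density associated with its partition function $W(y)$. This partition function is the product of those of the subtrees below the root, which are independent, and of a star evaluated at their root means. By (\ref{chain}), the equation $T_t\mu=\mu$ and induction on $R$, the root mean $f(y)$ is generated under $\rho$ by the trial $\mu$. Consequently
\begin{equation}
V(\mu)\leq\e\rho\,(f(y)-g)^2\quad\mbox{for every $\F_0$-measurable }g.
\label{Vtree}
\end{equation}

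{\it Step 1. If $t_0>0$, then the law of $y$ tends to $\zeta$ and $\e\la|y^\gamma-\la y\ra|\ra\to0$.}

By (\ref{near}), $\e\la|\mu_n-\zeta_n|\ra\to0$ for each $n$. Let $\hat\pi$ be the conditional law of the pair $(x,y)=(\la y\ra,y^\gamma)$ given the cascade and the sample $\gamma$. Its moments of $x^n$ and of $yx^n$ are averages of $\mu_n$ and of $\mu_{n+1}$, so they tend in probability to $\zeta_n$ and $\zeta_{n+1}$. Along a subsequence, $\hat\pi$ therefore converges in distribution to a random refinement $\pi$ of $\zeta$.

For $p$ independent inputs, expanding the square gives
$$
\e\bigl(\la y_1\cdots y_p\ra-\la y_1\ra\cdots\la y_p\ra\bigr)^2\to\zeta_2^p-2\zeta_2^p+\zeta_2^p=0.
$$
Hence $\la w\ra$ and $\la z\ra$ may be replaced in (\ref{zerocomplexity}) by $w(x)$ and $z(x)$, with an error $o(1)$. Here the ratios for the star lie between $(1-b)^k$ and $(1-b)^{-k}$, which justifies the passage to the limit. Given the cascade and $\gamma$, the pairs of inputs are i.i.d. with law $\hat\pi$. So (\ref{zerocomplexity}) becomes
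$$
\e\,\Sigma\bigl(t_0\delta_\pi+(1-t_0)\delta_{\pi_0}\bigr)=0.
$$
By (iii) and Proposition \ref{mix}(b), the minimum of $\Sigma$ over mixtures is $0$ and is attained only at point masses. As $0<t_0<1$, we get $\pi=\pi_0$ almost surely, which proves the claim.

{\it Step 2. For any $t_0$, the law of $y$ tends to $\zeta$ and $V(\mu)\to0$.}

If $t_0=0$ this follows from $T_t\mu=\mu$, because with probability $e^{-t\alpha K}\to1$ the star has no inputs from $\mu$. Let $t_0>0$ and fix $R$. Under $\rho$, each term $\log([W]_l/[W]_{l-1})$ has nonnegative mean, as this mean is a positive multiple of a relative entropy. Since $m_l\leq1$, (\ref{scaling}) and Step 1 give
$$
\e\rho\log\rho\leq\e\bigl\langle\Lambda(W/\la W\ra)\bigr\rangle\to0 .
$$
Thus $\rho\to1$ in $L^1$. In (\ref{Vtree}), take for $g$ the conditional mean of $f$ given the tree, computed with i.i.d. priors from $\zeta$. The Efron--Stein inequality and (\ref{influence}) give $\limsup V(\mu)\leq Ct_0^R$, and $R$ is arbitrary.

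{\it Step 3. Contraction.}

For a leaf $i$ put $\bar y_i=\e_0y_i$ and $\eps_i=\max_l\e_l|y_i-\bar y_i|\leq1$. Doob's inequality gives $\e\eps_i^2\leq4V(\mu)$, whatever the depth of $\mu$. All partial derivatives of $\log W$ are bounded by $L=b/(1-b)$. Since $\exp\e_l\log W\leq[W]_l\leq\e_lW$ and the paths are independent,
$$
|\log[W]_l-\log W(\bar y)|\leq e^L\sum_i\eps_i .
$$
Now $\log\rho=m_r\log[W]_r-\sum_{l<r}(m_{l+1}-m_l)\log[W]_l$, with $m_0=0$. These coefficients add up to $0$, and their absolute values add up to at most $2$. Therefore
$$
\rho\leq\prod_iu_i,\qquad u_i=\exp(2e^L\eps_i).
$$
Given $\F_0$, tilting by $\prod_iu_i$ leaves the paths independent. Take for $g$ in (\ref{Vtree}) the mean of $f$ under this tilted product measure, and apply the Efron--Stein inequality to that measure. If $f^i$ denotes $f$ with $y_i$ replaced by $\bar y_i$, we get
$$
V(\mu)\leq\e\sum_i(f-f^i)^2\prod_ju_j
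\leq C\,V(\mu)\;\e\sum_i\Delta_i^2\prod_{j\neq i}u_j .
$$
We used that $|f-f^i|\leq(1-b)^{-1}\Delta_i|y_i-\bar y_i|$, that $u_i$ is bounded, and that $\Delta_i$ does not involve leaf $i$. The constant $C$ depends only on $b$. For fixed $R$, Step 2 and the exponential moments of the number of leaves show that the last expectation tends to the left side of (\ref{influence}) at $t_0$. Because $t_0<1$, a large $R$ gives $V(\mu)\leq V(\mu)/2$ eventually. This is the required contradiction, so $e(1)=0$, which is (i).
\qed

\section{The criterion at zero temperature.}

From now on $K\geq3$ and $h\equiv1$. A superscript $b$ indicates the value of the parameter, and no superscript means $b=1$. Let $\asat$ be the supremum of the densities at which the formula is satisfiable with probability tending to one. By Carenini's theorem \cite{Car} this is the satisfiability threshold. Define
$$
S(\alpha)=\lim_{b\uparrow1}F^b(\alpha).
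$$
The limit is decreasing, and $S(\alpha)\geq0$ for $\alpha<\asat$ by the concentration of $\log Z_N^b$. Each $F^b$ is continuous and nonincreasing in $\alpha$, so $S$ is nonincreasing and left-continuous.

\begin{theorem}\label{zero}
Let $0<\alpha<\asat$. Then (\ref{Phi}) has a minimizer at $b=1$, and $S(\alpha)\leq\Phi_0$. For any minimizer $\zeta$, the equality $S(\alpha)=\Phi_0$ holds if and only if $\Sigma(\pi)\geq0$ for every refinement $\pi$ of $\zeta$ such that $T\pi=\pi$.
\end{theorem}

The constants of Section 4 diverge as $b\uparrow1$. We will instead apply Theorem \ref{positive} to the $t$-model with $t<1$ fixed. This needs some compactness.

\begin{proposition}\label{hard}
Let $\alpha$ range over a compact subset of $(0,\asat)$ and $b$ over $[1/2,1]$.

(a) The functional $\Phi^b(M)$ is lower semicontinuous in $(\alpha,b,M)$. On each of its sublevel sets, $\log z$ is uniformly integrable.

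(b) Proposition \ref{mix}(a) holds at $b=1$. Under a minimizer $\zeta$, all moments of $1/(1-x)$ are finite, and Propositions \ref{mix}(b) and \ref{KS} hold for this $\zeta$.
\end{proposition}

{\bf Proof.} (a) Fix $\alpha'<\asat$ above the given range and let $\lambda=(\alpha/\alpha')^{1/(K-1)}$. Obtain $M'$ from $M$ by replacing each $\zeta$ by $\lambda\zeta+(1-\lambda)\delta_{1/2}$. In the star of $M'$ at density $\alpha'$, the clauses with no replaced input form the star of $M$ at density $\alpha$, and the other clauses only decrease $z$. Also $\Xi^b(M')\leq\lambda^K\Xi^b(M)+\log2$. For $b<1$, Proposition \ref{mix}(a) and (\ref{upper}) at density $\alpha'$ give
$$
0\leq F^b(\alpha')\leq\Phi^b(M)-(1-\lambda)\alpha(K-1)\Xi^b(M)+\alpha'(K-1)\log2 .
$$
So $\Xi^b$ is bounded on sublevel sets of $\Phi^b$. This extends to $b=1$ by monotone convergence.

Write $p(u)=\zeta(1-x<e^{-u})$. Then $\Xi^b(\zeta)\geq p(u)^K(u-\log(K+1))$. A factor in (\ref{star}) is less than $e^{-u}$ only if each of its $K-1$ inputs exceeds $1-e^{-u}$. On a sublevel set this has probability at most $\int p(u)^{K-1}dM\leq Cu^{-(K-1)/K}$, and a union bound gives the same estimate for $\p(z_\sigma<e^{-u})$. By Poisson thinning, $z_0$ and $z_1$ are independent. Hence
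\begin{equation}
\p(-\log z>u)\leq Cu^{-2(K-1)/K}\leq Cu^{-4/3},\qquad u\geq1.
\label{tail}
\end{equation}
Since $z\leq2$, this proves uniform integrability. Fatou's lemma for $\Xi^b$ completes (a).

(b) A minimizing mixture $M$ exists by (a). For $\nu=TM$, the bound on $z_0$ gives $\nu(1-x<e^{-u})\leq Cu^{-(K-1)/K}$, so $\Xi(\nu)<\infty$. Along the segment from $M$ to $\delta_\nu$, the change in $\log z$ caused by one more clause also satisfies (\ref{tail}), uniformly in $b$. Indeed, a large change requires both the output of the star and the new inputs to be extreme. The formula for the derivative along the segment therefore passes to the limit $b\uparrow1$, and (\ref{first}) holds. Thus $M=\delta_\zeta$ with $T\zeta=\zeta$.

Let $Q=1/(1-x)$, which is finite almost surely. By the equation $T\zeta=\zeta$, it is stochastically dominated by $2\prod_a\min(Q_a,Q'_a)$, where there are $\Poi(\alpha K/2)$ factors and all the $Q$'s are independent copies. The same holds for $Q\wedge L$. So $H(\lambda)=\e(Q\wedge L)^\lambda$ satisfies, for $u\geq1$,
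$$
H(\lambda)\leq2^\lambda\exp\Bigl(\frac{\alpha K}2\bigl(u^\lambda-1+H(\lambda)\p(Q>u)\bigr)\Bigr).
$$
Choose $u$ large and then $\lambda_0>0$ small, independently of $L$, so that the right side is less than $2$ whenever $\lambda\leq\lambda_0$ and $H(\lambda)\leq2$. As $H$ is continuous and $H(0)=1$, we get $H(\lambda_0)<2$, and thus $\e Q^{\lambda_0}<\infty$. The inequality $\e\min(Q,Q')^{2\lambda}\leq(\e Q^\lambda)^2$ now lets us double the exponent indefinitely. It follows that $1/w(x)$ and $1/z(x)$ have all moments. They dominate the ratios and the series in the proofs of Propositions \ref{mix}(b) and \ref{KS}, which apply unchanged.
\qed

We also need three standard facts about channels; see \cite{PW}. For a channel $\sigma\to Y$ with binary input, let $\eta$ be the least number such that $I(U;Y)\leq\eta I(U;\sigma)$ for all Markov chains $U\to\sigma\to Y$. First, $\eta$ is at most the total variation distance between the two output laws, and vanishes only if they coincide. Second, if $Y$ is binary, $\eta$ is the supremum over input laws of the squared correlation of $\sigma$ and $Y$. Third, suppose that independent channels with coefficients $\eta_i$ are applied to spins $\sigma_i$, and let the random set $A$ contain each $i$ independently with probability $\eta_i$. Then, for any joint law of $U$ and the spins,
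\begin{equation}
I\bigl(U;(Y_i)\bigr)\leq I\bigl(U;(\sigma_i)_{i\in A}\,|\,A\bigr).
\label{erasure}
\end{equation}

{\bf Proof of Theorem \ref{zero}.} Let $\zeta$ be a minimizer and $\pi$ a refinement of it. Letting $b\uparrow1$ in (\ref{upper}), we see by monotone convergence that $S(\alpha)$ is at most $\Phi(\zeta)$, and also at most the value of the depth-one trial defined by $\pi$. The left derivative of this value at $m_1=1$ is $-\Sigma(\pi)$. So $\Sigma(\pi)<0$ implies $S(\alpha)<\Phi_0$.

Conversely, suppose that $\Sigma\geq0$ on the fixed points. By Proposition \ref{hard}(b), $\Sigma\geq0$ on all mixtures of refinements of $\zeta$. Fix $t\in(0,1)$. Consider the $t$-model at parameter $b<1$, with unary factors built from this $\zeta$, and let $\zeta^b$ minimize its replica-symmetric functional $P_t^b$. Then
$$
\Phi^b\bigl(t\delta_{\zeta^b}+(1-t)\delta_\zeta\bigr)\leq\Phi^b(\zeta)\to\Phi_0\quad\mbox{as }b\uparrow1.
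$$
By Proposition \ref{hard}, every limit point of these mixtures minimizes $\Phi$ and so is a point mass. Therefore
\begin{equation}
\zeta^b\to\zeta,\qquad P_t^b(\zeta^b)\to\Phi_0-(1-t)\alpha(K-1)\Xi(\zeta).
\label{blimit}
\end{equation}

We claim that the $t$-model satisfies condition (iv) of Theorem \ref{positive} for all $b$ close to $1$. If not, then along a sequence $b\uparrow1$ its cavity equation has solutions $\pi^b$ that refine $\zeta^b$ and have negative complexity. We may assume that they converge to a refinement $\pi$ of $\zeta$. Fatou's lemma applies to the first term of (\ref{Sigma}). In the second term, the conditional mean of the integrand, given the star and the $x$'s, lies between $0$ and $\log(2/z(x))$. By Proposition \ref{hard}(a) small values of $z(x)$ are negligible, so this term converges. Thus $\Sigma(t\delta_\pi+(1-t)\delta_{\pi_0})\leq0$, which forces $\pi=\pi_0$.

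Given $x$, view $\pi^b$ as the channel whose output laws are $(y/x)\pi^b(dy|x)$ for the spin $1$ and $((1-y)/(1-x))\pi^b(dy|x)$ for the spin $0$. Let $\eta(x)$ be its coefficient and $\bar\eta=\e\eta(x)$. Since $\pi^b$ is not trivial, $\bar\eta>0$. On the other hand
$$
\eta(x)\leq\min\Bigl(1,\frac{\e(|y-x|\,|\,x)}{2x(1-x)}\Bigr),
$$
so $\bar\eta\to0$.

Take the $t$-tree of depth $R\geq3$, with priors from $\zeta^b$, and observe its leaves through these channels. By the cavity equation, the prior and posterior means of the root have law $\pi^b$. Given the prior mean of the root, the tree and the priors of the leaves are independent of the root spin, and adding them to the observation can only increase the coefficient. So (\ref{erasure}) yields
\begin{equation}
\bar\eta\leq\bar\eta\;\e\sum_i\kappa_i+\bar\eta^2\,\e(\mbox{number of leaves})^2,
\label{eta}
\end{equation}
where $\kappa_i$ is any upper bound, not depending on $x_i$, for the coefficient of the channel from the root spin to the spin at leaf $i$.

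To find $\kappa_i$, let $B$ be the $2\times2$ matrix of weights of the two end spins of the chain, without their own priors. Up to normalization $B=B_1B'B_R$, where $B_1$ and $B_R$ are the end clauses and $B'$ is the joint law of the ends of the inner chain of length $R-2$. Then $|\det B|\leq|\det B'|=|\Cov_{R-2}|$. Since $K\geq3$, the inputs $x_{1,1}$ and $x_{R,1}$ exist, and all entries of $B$ are at least $(1-x_{1,1})(1-x_{R,1})$. For any priors at the ends, the squared correlation is at most $(\det B)^2/(\min B)^4$. We may therefore take
$$
\kappa_i=\min\Bigl(1,\frac{\Cov_{R-2}^2}{(1-x_{1,1})^4(1-x_{R,1})^4}\Bigr).
$$
The three factors in the fraction are independent. By (\ref{blimit}) and Propositions \ref{hard}(b) and \ref{KS}, $\limsup_{b\uparrow1}\e\sum_i\kappa_i\leq Ct^R$. For large $R$, (\ref{eta}) contradicts $0<\bar\eta\to0$, and the claim is proved.

By Theorem \ref{positive}, the free energy of the $t$-model equals $P_t^b(\zeta^b)$ for $b$ close to $1$. Removing the unary factors increases it to $F^b(t\alpha)$. So (\ref{blimit}) gives
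$$
S(t\alpha)\geq\Phi_0-(1-t)\alpha(K-1)\Xi(\zeta).
$$
Let $t\uparrow1$ and use the left-continuity of $S$.
\qed

\section{The number of satisfying assignments.}

Let $\E$ be the event that no clause repeats a variable. Its probability stays bounded away from zero, and conditioning on it gives the usual random $K$-sat formula with a Poisson number of clauses. Let ${\cal C}$ be the set of densities $\alpha<\asat$ for which, at $b=1$, some refinement $\pi$ of a minimizer of $\Phi$ has $T\pi=\pi$ and $\Sigma(\pi)<0$. Put
$$
\acond=\inf\bigl({\cal C}\cup\{\asat\}\bigr).
$$

\begin{theorem}\label{count}
Let $K\geq3$, $b=1$, and condition on $\E$. If $\alpha<\acond$, then
$$
\frac1N\log Z_N\to\Phi_0(\alpha)\quad\mbox{in probability}.
$$
If $\alpha\in{\cal C}$, there is $\eps>0$ such that $N^{-1}\log Z_N\leq\Phi_0(\alpha)-\eps$ with probability tending to one.
\end{theorem}

The replica-symmetric formula for the number of solutions was proposed by Monasson and Zecchina \cite{MZ}. It was proved for $K=2$ in \cite{A2}, and for $K\geq3$ up to the Gibbs uniqueness threshold in \cite{CG}. Theorem \ref{count} identifies the first density at which it fails. As in \cite{CKPZ}, the description is variational and involves all solutions of the cavity equation. We do not evaluate $\acond$, nor do we prove that $\acond<\asat$; numerical predictions can be found in \cite{MRS}.

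It remains to pass from assignments that violate few clauses to true solutions. For this we adapt to counting the comparison of short and long clauses due to Carenini \cite{Car} and the deletion argument of \cite{OAI3}, in the form described in \cite{Pan2}. Those works concern the existence of a solution.

\begin{proposition}\label{exact}
If $\alpha<\alpha'<\asat$ and $\eps>0$, then at density $\alpha$ and $b=1$,
$$
\p\bigl(\E,\ Z_N<e^{N(S(\alpha')-\eps)}\bigr)\to0 .
$$
\end{proposition}

{\bf Proof.} Put $L=e^{N(S(\alpha')-\eps)}$. For $r\leq N/3$, an {\it $r$-candidate} is a set $D$ of $r$ deleted variables together with an assignment of the others. It survives a clause if the clause meets $D$ or is satisfied. On $N$ or $N-1$ variables, a random $K$-clause kills a given candidate with probability at least $4^{-K}$. Consequently,
\begin{equation}
\mbox{the expected fraction of a family that survives $j$ clauses is at most }e^{-j/C}.
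\label{thin}
\end{equation}

{\it Step 1.} Let $U$ be a family of candidates and let $\lambda\leq\alpha'K$. Suppose that with probability at least $p$, a list of $\Poi(\lambda)$ random $(K-1)$-clauses leaves fewer than $L$ survivors in $U$. We claim that
\begin{equation}
\p(\mbox{$j$ random $K$-clauses leave at least $L$ survivors in $U$})\leq2\exp(-jp^{3/2}/C).
\label{compare}
\end{equation}
For any family, call a literal blocked if fewer than $L$ members satisfy it or delete its variable, and let $\theta$ be the fraction of blocked literals. A $(K-1)$-clause leaves fewer than $L$ survivors with probability at most $\theta^{K-1}$. A batch of $\ell$ random $K$-clauses leaves fewer than $KL$ survivors with probability at least $1-(1-\theta^K)^\ell$. Since $\log(1-\theta^{K-1})/\log(1-\theta^K)\leq C/\theta$, the second bound is at least the first unless $\theta\leq C/\ell$. Replacing the short clause by the batch, and $L$ by $KL$, thus loses probability at most $C\ell^{-2}$.

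Replace in this way, one at a time and conditionally on all the other clauses, the $k$ short clauses of the list, taking $\ell=\lceil Cp^{-1/2}\rceil$. Then use $\lceil C(k+\log(4/p))\rceil$ further clauses and (\ref{thin}) to remove the accumulated factor $K^k$. This experiment uses at most $Cp^{-1/2}$ clauses on average, and leaves fewer than $L$ survivors with probability at least $p/2$. By repeating it and using Wald's identity, we see that the expected number of clauses needed is at most $Cp^{-3/2}$. Markov's inequality on independent blocks of clauses gives (\ref{compare}).

{\it Step 2.} Let clauses arrive at rate one. Let $Y_r(u)$ count the $r$-candidates that survive up to time $u$. Let $Y_r^i(u)$ be the same count for the variables other than $i$ and the clauses that avoid $i$. Define
$$
\tau_r=\inf\{u:Y_r(u)<L\}\wedge\alpha'N,\qquad
\tau_r^i=\inf\Bigl\{u:Y_r^i(u)<\frac{r+1}{2N}L\Bigr\}\wedge\alpha'N,
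$$
and put $X_i=(\tau_r^i-\tau_r)_+1_\E$ and $A=\log(2N/(r+1))$. We show that $\|X_i\|_{6/5}\leq CA$.

Consider the clauses arriving before $\alpha'N$ that contain $i$ exactly once. According to the sign of $i$, they give two independent Poisson lists of $(K-1)$-clauses, which are independent of the clauses avoiding $i$. Given the latter, let $p(u)$ be the probability that one such list leaves fewer than $L$ of the candidates counted by $Y_r^i(u)$. This function is nondecreasing. Let $\tau$ be the first time at which it exceeds a given $p$.

If $X_i>0$, then $Y_r(\tau_r)<L$. Giving variable $i$ either value, we see that both lists leave fewer than $L$ of the candidates counted by $Y_r^i(\tau_r)$. If in addition $\tau_r<\tau$, the same is true of the smaller family present just before $\tau\wedge\alpha'N$. This family is independent of the lists, so $\p(X_i>0,\tau_r<\tau)\leq p^2$. If $\tau\leq\tau_r$, then $X_i\leq(\tau_r^i-\tau)_+$. Since $\tau$ is a stopping time for the clauses avoiding $i$, we may apply (\ref{compare}) and then (\ref{thin}) to the clauses that follow it. For $u\geq1$ and $p=u^{-0.65}$ we get
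$$
\p(X_i>u+CA)\leq u^{-1.3}+C\exp(-u^{0.025}/C),
$$
which proves the moment bound.

{\it Step 3.} The number $Y_r^i$ counts the surviving $(r+1)$-candidates that delete $i$. So $Y_r^i\leq Y_{r+1}$ and $\sum_iY_r^i=(r+1)Y_{r+1}$. It follows that at least $(r+1)/2$ indices have $Y_r^i\geq(r+1)Y_{r+1}/(2N)$. Applying this just before $\tau_{r+1}$, we find that at least $(r+1)/2$ indices have $\tau_r^i\geq\tau_{r+1}$. Therefore
$$
\e(\tau_{r+1}-\tau_r)_+1_\E\leq\Bigl(\frac2{r+1}\sum_i\e X_i^{6/5}\Bigr)^{5/6}
\leq C\Bigl(\frac N{r+1}\Bigr)^{5/6}\log\frac{2N}{r+1}.
$$
For small $\delta>0$ and $r=\lfloor\delta N\rfloor$, summation gives
\begin{equation}
\e(\tau_r-\tau_0)_+1_\E\leq CN\delta^{1/6}\log(1/\delta).
\label{delay}
\end{equation}

At density $\alpha'$ and any fixed $b<1$, we have $Z_N^b\geq e^{N(S(\alpha')-\eps/4)}$ with probability tending to one. The assignments that violate more than $r$ clauses contribute at most $2^N(1-b)^r$, which is negligible for $b$ close to $1$. So at least $e^{N(S(\alpha')-\eps/2)}$ assignments violate at most $r$ clauses. Each of them yields a surviving $r$-candidate, and each candidate comes from at most $2^r$ assignments. If $\delta\log2\leq\eps/2$, we conclude that $\p(\tau_r=\alpha'N)\to1$. By (\ref{delay}),
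$$
\limsup_{N\to\infty}\p(\E,\ \tau_0\leq\alpha N)\leq\frac{C\delta^{1/6}\log(1/\delta)}{\alpha'-\alpha},
$$
and we let $\delta\to0$.
\qed

{\bf Proof of Theorem \ref{count}.} Since $Z_N\leq Z_N^b$ and $\log Z_N^b$ is concentrated, we have $N^{-1}\log Z_N\leq S(\alpha)+\eps$ with probability tending to one, for every $\eps>0$. By Theorem \ref{zero}, this proves the second assertion and the upper bound in the first. If $\alpha<\alpha'<\acond$, then $S(\alpha')=\Phi_0(\alpha')$ by Theorem \ref{zero}. Proposition \ref{hard}(a) and compactness give $\liminf_{\alpha'\downarrow\alpha}\Phi_0(\alpha')\geq\Phi_0(\alpha)$. The lower bound now follows from Proposition \ref{exact}.
\qed

\end{document}
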